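\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
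\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}

\title[Stable birational types of moduli of rank two bundles]
{Stable birational types of moduli of rank two bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let \(C\) and \(C'\) be smooth projective complex curves of genus at
least two. We prove that their moduli stacks of \(\SL_2\)-bundles are
stably birational if and only if their Jacobians are related by an
isogeny of odd degree. In that case the coarse moduli spaces are
stably birational as well. In particular, every Coble quartic is stably
birational to a dense set of other Coble quartics. For sufficiency, we
twist the moduli space by a quaternion algebra and parametrize it by
isotropic sections of a quadratic bundle of rank eight. For necessity,
we recover the isogeny from the residue of a reduced-norm invariant.
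\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let \(C\) be a smooth projective complex curve of genus \(g\geq2\), and
let \(\SU_C(r,\xi)\) be the moduli space of stable bundles of rank
\(r\) and determinant \(\xi\). These varieties are unirational.
Newstead \cite{Ne} proved that many of them are rational. King and
Schofield \cite{KS} showed that \(\SU_C(r,\xi)\) is birational to the
product of an affine space with \(\SU_C(h,\OO_C)\), where
\(h=\gcd(r,\deg\xi)\). This settles the coprime case. The first
remaining case is
\[
 M(C)=\SU_C(2,\OO_C).
\]
Narasimhan and Ramanan \cite{NR69,NR87} identified its natural
compactification with \(\PP^3\) when \(g=2\), and with the Coble quartic
hypersurface in \(\PP^7\) when \(C\) is a smooth plane quartic.

Ramanan \cite{Ra} proved that no open subset of \(M(C)\) carries a
Poincar\'e bundle. The obstruction is a nonzero class
\[
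 \gamma_C\in\Br\bigl(\CC(M(C))\bigr)[2];
\]
see also \cite{BBGN}. The stack of stable \(\SL_2\)-bundles is a
\(\mu_2\)-gerbe over \(M(C)\) with generic class \(\gamma_C\). Its
birational geometry is therefore that of the pair \((M(C),\gamma_C)\).
Hoffmann \cite{Ho} extended the reduction of King and Schofield to
moduli stacks. Both reductions keep the curve fixed.

For \(g\geq3\), the isomorphism class of the compactified moduli space
determines \(C\), by the Torelli theorem of Kouvidakis and Pantev
\cite{KP}. One may ask how much of the curve survives in the stable
birational type. For hypersurfaces, the variation of stable birational
types was studied by Shinder \cite{Sh}. Voisin \cite{Vo} recently
obtained Torelli and countability statements for the stable birational
types of several families of Fano varieties.

We answer this question completely for the moduli stack. Write \(J\)
and \(J'\) for the Jacobians of \(C\) and \(C'\).

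\begin{theorem}\label{thm:main}
Let \(C\) and \(C'\) be smooth projective complex curves of genus at
least two. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is an isogeny \(J\to J'\) of odd degree.
\item[(b)] For some \(r,r'\geq0\), there is a birational map
\[
 M(C)\times\PP^r\dashrightarrow M(C')\times\PP^{r'}
\]
under which \(\gamma_{C'}\) pulls back to \(\gamma_C\).
\end{enumerate}
\end{theorem}

\noindent\textbf{Outline of Proof.}
Let \(A=(a,b)\) be the generic quaternion algebra over \(K=\CC(a,b)\).
Twisting the moduli space of framed bundles by \(A\) gives a
\(K\)-variety \(X\), and likewise \(X'\) for \(C'\). Condition (b) says
that \(X\) and \(X'\) are stably birational over \(K\). A point of
\(X\) over a field \(F\) is a rank-one \(A\)-module \(E\) on \(C_F\)
with a norm form \(n\). The values of this form define a class
\(\rho(E)\) in a group
\[
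 \cR(C,F)\subset F(C)^\times/F^\times\Nrd(A_{F(C)}^\times).
\]
Groups of this kind were introduced in the study of zero-cycles on
conic and quadric bundles by Bloch \cite{Bl}, Colliot-Th\'el\`ene and
Sansuc \cite{CS}, and Colliot-Th\'el\`ene and Skorobogatov \cite{CSk}.

Fix a module \((E_0,n_0)\), and consider the equation
\begin{equation}\label{eq:norms}
 n(\varphi)=n_0(\psi),\qquad
 \varphi\in H^0(E\otimes\cL),\quad \psi\in H^0(E_0\otimes\cL),
\end{equation}
where \(\cL\) has large degree. The variety of triples
\((E,\varphi,\psi)\) has two projections. The projection to \(\psi\)
shows that it is rational, because \(E\) is recovered by Hecke
modifications along the zeros of \(n_0(\psi)\). The fiber of the
projection to \(E\) consists of isotropic sections of a quadratic
bundle of rank eight. It becomes rational as soon as
\(\rho(E)=\rho(E_0)\). This variety plays the role that universal
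torsors play in the stable rationality constructions of
\cite{BCSS,TZ}. We deduce that \(X\) and \(X'\) are stably birational
exactly when the functors \(\cR(C,-)\) and \(\cR(C',-)\) are
isomorphic.

These functors have exponent two, and homomorphisms of Jacobians act on
them. An isogeny of odd degree therefore induces an isomorphism. For
the converse, we evaluate the functors on Laurent series fields in
\(b\). There they are described by line bundles with trivial norm for
the extension defined by \(\sqrt a\). The generic such line bundle
produces a homomorphism \(J\to J'\) that is injective on two-torsion.

Forgetting the Brauer classes gives the following statement about the
coarse spaces. Its second part shows that the stable birational Torelli
theorem fails for every curve of genus three.

\begin{corollary}\label{cor:coarse}
\leavevmode
\begin{enumerate}
\item Suppose that \(J\) and \(J'\) are related by an isogeny of odd
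degree. Then \(\SU_C(r,\xi)\) and \(\SU_{C'}(r',\xi')\) are stably
birational whenever \(\gcd(r,\deg\xi)=\gcd(r',\deg\xi')=2\).
\item Let \(C\) have genus three. The curves \(C'\) for which \(M(C')\)
is stably birational to \(M(C)\) are dense in \(\cM_3\) for the
analytic topology.
\end{enumerate}
\end{corollary}

\medskip
\noindent\textbf{Outline.}
Section~2 defines the groups \(\cR(C,F)\), establishes their behavior
under isogenies and reduction, and constructs the twisted moduli
spaces. Section~3.1 studies isotropic sections of quadratic bundles.
Section~3.2 builds the rational parametrization defined by
\eqref{eq:norms}, and Section~3.3 derives the criterion for stable
birationality. Section~3.4 recovers the isogeny and proves
Theorem~\ref{thm:main} and Corollary~\ref{cor:coarse}.

\section{Preliminaries}\label{sec:preliminaries}

All fields contain \(\CC\). We fix a point \(p\in C(\CC)\), a field
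\(K\), and a quaternion algebra \(A\) over \(K\). The letters
\(F,L,\Omega\) denote extensions of \(K\). Since \(C\) has a rational
point, \(\Pic^0(C_F)=J(F)\), and \(F(C)\) splits \(A\) if and only if
\(F\) does.

\subsection{Reduced norms and divisors}

Put
\[
 D(L)=\Nrd(A_L^\times)\subset L^\times.
\]
This group contains the squares. It is generated by the norms from
finite extensions of \(L\) that split \(A\); see
\cite[Section~2.6]{GS}. In particular,
\begin{equation}\label{eq:norm-principle}
 N_{L'/L}\bigl(D(L')\bigr)\subset D(L)
\end{equation}
for every finite extension \(L'/L\).

Let \(\Div_A(C_F)\) be the group of divisors whose coefficient is even
at every closed point \(z\) for which \(A_{F(z)}\) is a division
algebra. It is generated by the pushforwards \(N_{L/F}(z)\), where
\(L/F\) is a finite extension splitting \(A\) and \(z\in C(L)\). If
\(A_{F(z)}\) is a division algebra, then the reduced norm is
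anisotropic modulo \(z\), so its values have even order at \(z\). Thus
\(\dv D(F(C))\subset\Div_A(C_F)\).

\begin{definition}
Let \(G(C,F)\) be the group of \(f\in F(C)^\times\) with
\(\dv f\in\Div_A(C_F)\). We put
\[
 \cR(C,F)=G(C,F)/F^\times D(F(C)).
\]
\end{definition}

This group is killed by two and is functorial in \(F\). Taking divisors
gives an exact sequence
\begin{equation}\label{eq:exact}
 0\longrightarrow\cR(C,F)\longrightarrow
 \frac{\Div_A(C_F)}{\dv D(F(C))}\longrightarrow\Pic(C_F).
\end{equation}

\begin{lemma}\label{lem:homotopy}
The map \(\cR(C,F)\to\cR(C,F(t))\) is bijective.
\end{lemma}
\begin{proof}
Suppose that \(f\in F(C)^\times\) equals \(h\Nrd(x)\), with
\(h\in F(t)^\times\) and \(x\in A_{F(C)(t)}\). Specializing \(t\) to a
general element of \(F\) shows that \(f\in F^\times D(F(C))\). This
proves injectivity.

Let \(f\in G(C,F(t))\). Write
\[
 f=f_0\prod_iP_i^{n_i},\qquad f_0\in F(C)^\times,
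\]
with distinct monic irreducible polynomials \(P_i\in F(C)[t]\). The
factors lying in \(F[t]\) are constants over \(F(t)\). Since \(F\) is
algebraically closed in \(F(C)\), each other factor defines a closed
point of \(C_{F(t)}\), with residue field \(L_i=F(C)[t]/(P_i)\). If
\(n_i\) is odd, then \(L_i\) splits \(A\). In that case
\[
 P_i=N_{L_i(t)/F(C)(t)}(t-\theta_i)
\]
is a reduced norm, where \(\theta_i\in L_i\) is a root of \(P_i\).
Hence \(f\) and \(f_0\) have the same class, and
\(f_0\in G(C,F(t))\). A purely transcendental extension does not split
a division algebra, so \(f_0\in G(C,F)\).
\end{proof}

\subsection{The action of isogenies}

Let \(f\in G(C,F)\), let \(L\supset F\), and let \(\delta=\sum n_zz\)
be a divisor of degree zero on \(C_L\) disjoint from \(\dv f\). Put
\[
 \langle f,\delta\rangle=f(\delta)
 =\prod_zN_{L(z)/L}\bigl(f(z)\bigr)^{n_z}\in L^\times/D(L).
\]
If \(\delta=\dv h\), Weil reciprocity gives \(f(\delta)=h(\dv f)\).
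This is a product of squares and of norms from splitting fields, and
hence lies in \(D(L)\). The pairing therefore depends only on the
linear equivalence class of \(\delta\). It is trivial for
\(f\in F^\times\). It is also trivial for \(f=\Nrd(x)\): move
\(\delta\) away from the poles of \(x\) and apply
\eqref{eq:norm-principle}. We obtain a bilinear pairing
\begin{equation}\label{eq:pairing}
 \cR(C,F)\times J(L)\longrightarrow L^\times/D(L).
\end{equation}

These pairings, taken for all \(L\), determine the class of \(f\).
Indeed, take \(L=F(C)\) and \(\delta=\eta-q\), where \(\eta\) is the
generic point and \(q\in C(\CC)\) lies outside \(\dv f\). Then
\(\langle f,\delta\rangle=f/f(q)\).

\begin{proposition}\label{prop:isogeny}
An isogeny of odd degree between \(J\) and \(J'\) induces isomorphisms
\(\cR(C,F)\simeq\cR(C',F)\) that are compatible with extension of
\(F\).
\end{proposition}
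\begin{proof}
Every homomorphism \(u:J'\to J\) is induced by a divisor on
\(C\times C'\). Discard the components that are fibers and normalize
the others. We get smooth curves \(\Gamma_i\), finite maps
\(\pi_i:\Gamma_i\to C\) and \(\pi_i':\Gamma_i\to C'\), and integers
\(n_i\) with \(u=\sum n_i\pi_{i*}\pi_i'^*\). For \(f\in G(C,F)\), set
\[
 u^*f=\prod_iN_{\pi_i'}(\pi_i^*f)^{n_i}.
\]
The maps \(\pi'_{i*}\pi_i^*\) commute with pushforward from splitting
fields. Thus \(u^*f\in G(C',F)\). The projection formula gives
\[
 \langle u^*f,\delta'\rangle=\langle f,u\delta'\rangle
 \qquad\text{for }\delta'\in J'(L).
\]
Since the pairings \eqref{eq:pairing} determine classes, \(u^*\)
induces a homomorphism \(\cR(C,F)\to\cR(C',F)\) depending only on
\(u\). For the same reason, \((uv)^*=v^*u^*\), and multiplication by
an integer \(m\) induces the \(m\)-th power map.

Under the hypothesis, there are \(u:J'\to J\) and \(v:J\to J'\) such
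that \(uv\) and \(vu\) are multiplication by an odd integer. Both
groups are killed by two, so \(u^*\) and \(v^*\) are mutually inverse.
\end{proof}

\subsection{Reduction over Laurent series fields}

In this subsection, \(a\) is a nonsquare in a field \(\kappa\), and
\[
 \widetilde\kappa=\kappa(\sqrt a),\qquad F=\kappa((b)),\qquad
 A_F=(a,b).
\]
Let \(\sigma\) be the nontrivial automorphism of
\(\widetilde\kappa/\kappa\). The constant model of \(C\) over
\(\kappa[[b]]\) defines the Gauss valuation on \(F(C)\), with
uniformizer \(b\) and residue field \(\kappa(C)\).

\begin{lemma}\label{lem:reduction}
\leavevmode
\begin{enumerate}
\item Every class in \(\cR(C,F)\) is represented by a function
\(f\in\kappa(C)^\times\) such that \(\dv f=\delta+\sigma\delta\) for a
divisor \(\delta\) on \(C_{\widetilde\kappa}\).
\item For any such \(f\) and \(\delta\), the class of \(f\) in
\(\cR(C,F)\) is trivial if and only if
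\([\delta]\in(1-\sigma)\Pic(C_{\widetilde\kappa})\).
\end{enumerate}
\end{lemma}
\begin{proof}
For a finite extension \(L/F\), let \(J^+(L)\subset J(L)\) be the
kernel of reduction. It is uniquely divisible by Hensel's lemma. If
\(L\) splits \(A\), then \(N_{L/F}\) maps \(\Pic(C_L)\) to the middle
group of \eqref{eq:exact}. Let \(P^+\) be the subgroup generated by the
images of the groups \(J^+(L)\) for all such \(L\). It is divisible,
and its image in \(\Pic(C_F)\) lies in \(J^+(F)\). We claim that
\begin{equation}\label{eq:divisible}
 P^+\cap\cR(C,F)=0.
\end{equation}
Write an element of the intersection as \(2w\), with \(w\in P^+\).
Since \(J^+(F)\) is torsion free, \(w\) maps to zero in \(\Pic(C_F)\).
Hence \(w\in\cR(C,F)\) and \(2w=0\).

Now let \(f\in G(C,F)\). After multiplying by a power of \(b\), we may
assume that \(f\) is a unit for the Gauss valuation. Let
\(\bar f\in\kappa(C)^\times\) be its reduction. Write
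\[
 \dv f=\sum_in_iN_{L_i/F}(z_i),\qquad z_i\in C(L_i),
\]
where each \(L_i\) splits \(A\). Let \(e_i\) be the ramification index
of \(L_i/F\). Identify the residue field \(\lambda_i\) with the
algebraic closure of \(\kappa\) in \(L_i\), and let
\(\bar z_i\in C(\lambda_i)\subset C(L_i)\) be the reduction of \(z_i\).
Specialization of divisors gives
\[
 \dv\bar f=\sum_in_ie_iN_{\lambda_i/\kappa}(\bar z_i).
\]
The residue of \((a,b)\) over \(L_i\) is \(a^{e_i}\), and it is a
square. Thus \(e_i\) is even or \(\sqrt a\in\lambda_i\). In both cases
the \(i\)-th term is a norm from \(\widetilde\kappa\). Moreover,
\[
 \dv(f/\bar f)=\sum_in_iN_{L_i/F}(z_i-\bar z_i)
\]
has its class in \(P^+\). By \eqref{eq:divisible}, the functions \(f\)
and \(\bar f\) have the same class. This proves (1).

If \(\delta=\varepsilon-\sigma\varepsilon+\dv h\), then \(f\) is a
constant multiple of \(h\,\sigma(h)\), which is a reduced norm.
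Conversely, suppose that \(f\) is a constant multiple of a reduced norm
\[
 x_0\,\sigma(x_0)-b\,x_1\,\sigma(x_1),\qquad x_0,x_1\in F(\sqrt a)(C).
\]
The Gauss valuation is inert in \(F(\sqrt a)(C)\). When they are
nonzero, the first term has even valuation and the second has odd
valuation. Taking leading coefficients gives
\[
 f=c\,h\,\sigma(h),\qquad
 c\in\kappa^\times,\quad h\in\widetilde\kappa(C)^\times.
\]
The divisor \(\delta-\dv h\) is then killed by \(1+\sigma\). Since
\(\sigma\) permutes the closed points, this divisor has the form
\(\varepsilon-\sigma\varepsilon\). This proves (2).
\end{proof}

\subsection{Twisted moduli spaces}

\begin{definition}
An \(A\)-line over \(F\) is a vector bundle \(E\) of rank four on
\(C_F\), with a right action of \(A_F\) and a nondegenerate quadratic
form \(n:E\to\OO\) such that
\[
 n(ex)=n(e)\Nrd(x)
\]
for local sections \(e\) of \(E\) and \(x\) of \(A\otimes\OO\). A
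framing is an isomorphism of \(A_F\)-modules between the fiber \(E_p\)
and \(A_F\) that carries \(n\) to \(\Nrd\).
\end{definition}

If \(A_F\) is a matrix algebra, Morita equivalence gives
\begin{equation}\label{eq:split}
 E=V\oplus V,\qquad n(s_1,s_2)=s_1\wedge s_2,
\end{equation}
where \(V\) is a rank-two bundle with trivialized determinant. A
framing is then a basis of \(V_p\) of determinant one. We call an
\(A\)-line stable if the corresponding bundle \(V\) over
\(\overline F\) is stable.

The algebras \(\End(V_p)\) form an Azumaya algebra \(\cA\) on \(M(C)\),
whose generic class is \(\gamma_C\). Framed stable \(\SL_2\)-bundles
have no nontrivial automorphisms. Their fine moduli space is the
\(\PGL_2\)-torsor of trivializations of \(\cA\). Twisting it by \(A\)
gives the smooth, geometrically integral \(K\)-variety
\[
 X=X(C,A)=\Isom_{M(C)_K}(A,\cA).
\]
By descent, \(X\) is the fine moduli space of framed stable
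\(A\)-lines. We put \(X'=X(C',A)\).

\begin{lemma}\label{lem:translation}
Let \(K=\CC(a,b)\) and \(A=(a,b)\). Condition \textup{(b)} of
Theorem~\ref{thm:main} holds if and only if \(X\) and \(X'\) are stably
birational over \(K\).
\end{lemma}
\begin{proof}
Quaternion algebras with the same Brauer class are isomorphic. A
birational map as in (b) therefore identifies the generic fibers of the
two Azumaya algebras. It lifts to a \(K\)-birational map
\(X\times\PP^r\dashrightarrow X'\times\PP^{r'}\).

Conversely, consider \(K(X)\) as an extension of \(\CC(M(C))\). It is
the function field of the variety of pairs \((i,j)\) of invertible
anticommuting pure quaternions in \(\cA\), with \(a=i^2\) and
\(b=j^2\). This variety is open in a vector bundle of rank two over an
open subset of the three-dimensional space of pure quaternions. Hence
\(K(X)\) is purely transcendental over \(\CC(M(C))\), and \(\gamma_C\)
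pulls back to \((a,b)\). The same holds for \(C'\). A stable birational
equivalence over \(K\) fixes \(a\) and \(b\), so it gives (b).
\end{proof}

Let \(E\) be an \(A\)-line over \(F\), and let \(e\) generate its
generic fiber as an \(A_{F(C)}\)-module. If \(A_{F(z)}\) is a division
algebra, then \(n\) is anisotropic modulo \(z\). Thus
\(n(e)\in G(C,F)\). Its class
\[
 \rho(E)=[n(e)]\in\cR(C,F)
\]
does not depend on \(e\).

\begin{lemma}\label{lem:invariant}
\leavevmode
\begin{enumerate}
\item Every element of \(\cR(C,F)\) equals \(\rho(E)\) for some framed
\(A\)-line \(E\) over \(F\).
\item Two framed \(A\)-lines \((E,n)\) and \((E_0,n_0)\) satisfy
\(\rho(E)=\rho(E_0)\) if and only if \(n\perp-n_0\) is isotropic over
\(F(C)\).
\end{enumerate}
\end{lemma}
\begin{proof}
If \(F\) splits \(A\), then \(\cR(C,F)\) is trivial and \(n\) is
isotropic. We may therefore assume that \(A_F\) is a division algebra.

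Let \(f\in G(C,F)\). Its order at \(p\) is even. Multiplying by a
square and a constant, we arrange that \(f(p)=1\). For each point \(z\)
of \(\dv f\), choose \(x_z\in A_{F(C)}\) such that \(f\Nrd(x_z)\) is a
unit at \(z\). When the order of \(f\) is even, a scalar will do. When
it is odd, \(\Nrd\) is isotropic and nondegenerate modulo \(z\). It
then takes a value of order exactly one, so \(x_z\) again exists. Let
\(E\subset A_{F(C)}\) be the lattice with stalks
\(x_z(A\otimes\OO_z)\) at these points and \(A\otimes\OO_z\) elsewhere.
With \(n=f\Nrd\), it is a framed \(A\)-line with invariant \([f]\).

For (2), a nonzero isotropic vector is a pair of generators with
\(n(e)=n_0(e_0)\). This implies \(\rho(E)=\rho(E_0)\). Conversely,
equality of the invariants gives generators with
\(n(e)=c\,n_0(e_0)\), where \(c\in F^\times\). Both forms are
anisotropic modulo \(p\), so \(e\) and \(e_0\) have the same order at
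\(p\). We rescale them to make this order zero. Evaluating at \(p\) and
using the framings shows that \(c=\Nrd(x)\) for some
\(x\in A_F^\times\). Then \((e,e_0x)\) is isotropic.
\end{proof}

\section{Stable birational classification}\label{sec:classification}

\subsection{Isotropic sections of quadratic bundles}

Let \(c\geq2g\) be an integer. We call a vector bundle \(W\) on \(C_F\)
\(c\)-bounded if
\[
 H^1(W\otimes\cN)=H^1(W^\vee\otimes\cN)=0
\]
for every line bundle \(\cN\) of degree at least \(c\) on
\(C_{\overline F}\). Stable \(A\)-lines are \(2g\)-bounded. Suppose
that \(W\) is \(c\)-bounded of rank \(m\), and that \(\cL\) is a line
bundle of degree \(d\geq c\). Then
\begin{equation}\label{eq:sections}
 h^0(W\otimes\cL)\geq m(d-c),
\end{equation}
and \(W\otimes\cL\) is globally generated if \(d>c\).

A section \(s\in H^0(W\otimes\cL)\) will be called regular if
contraction with \(s\) gives a surjection
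\[
 H^0(W^\vee\otimes\cL)\longrightarrow H^0(\cL^2).
\]
The next proof sorts linear functionals by the degree of a divisor
supporting them, as in the geometric circle method; compare \cite{HL}.

\begin{lemma}\label{lem:regular}
Let \(F\) be algebraically closed, let \(W\) be \(c\)-bounded of rank
\(m\), and let \(\deg\cL=d\geq c\). The nowhere vanishing sections of
\(W\otimes\cL\) that are not regular form a set of dimension at most
\(2d+3m(c+1)\).
\end{lemma}
\begin{proof}
For a nonzero functional \(\lambda\) on \(H^0(\cL^2)\), put
\[
 W_\lambda=\{s\in H^0(W\otimes\cL):
 \lambda(s\cdot t)=0\text{ for all }t\in H^0(W^\vee\otimes\cL)\}.
\]
The sections that are not regular form the union of these spaces.

Since \(h^0(\cL(p))>h^0(\cL(-p))\), there is a nonzero section \(w\) of
\(\cL(p)\) such that \(\lambda\) kills \(w\cdot H^0(\cL(-p))\). Choose
an effective divisor \(Z\leq\dv w\) that is minimal with the property
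that \(\lambda\) kills \(H^0(\cL^2(-Z))\). Then
\(1\leq\deg Z\leq d+1\). In particular \(H^1(\cL^2(-Z))=0\), and
\(\lambda\) is a functional on \(\cL^2|_Z\). By minimality, it kills no
nonzero \(\OO_Z\)-submodule. It therefore defines a perfect pairing
between \((W\otimes\cL)|_Z\) and \((W^\vee\otimes\cL)|_Z\).

Suppose first that \(\deg Z\leq d-c\). Then
\(H^0(W^\vee\otimes\cL)\) surjects onto \((W^\vee\otimes\cL)|_Z\).
Hence every element of \(W_\lambda\) vanishes on \(Z\).

Otherwise \(-1\leq\deg\cL(-Z)<c\), and the perfect pairing gives
\[
 \dim W_\lambda\leq
 h^0(W\otimes\cL(-Z))+h^1(W^\vee\otimes\cL(-Z)).
\]
The second term is at most \(m(c+1)\), since it vanishes after twisting
by \((c+1)p\). To bound the first, embed \(\cL(-Z)\) in a line bundle
\(\cN\) of degree \(c\), and use
\[
 h^0(W\otimes\cN)+h^0(W^\vee\otimes\cN)=2m(c+1-g).
\]
Thus \(\dim W_\lambda\leq3m(c+1)\). The lemma follows because
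\([\lambda]\) varies in a projective space of dimension \(2d-g\).
\end{proof}

We also need a bound for the degree of an isotropic vector that is
independent of the ground field. It is a form of Cassels' theorem
\cite{Ca} for curves, and we adapt his argument.

\begin{lemma}\label{lem:cassels}
Let \(\cV\) be a bundle of rank eight on \(C_F\) with a nondegenerate
quadratic form \(q:\cV\to\OO\). If \(q\) is isotropic over \(F(C)\),
then \(\cV\) has an isotropic line subbundle of degree at least
\(-7g\).
\end{lemma}
\begin{proof}
By Riemann--Roch applied to twists by multiples of \(p\), a bundle of
rank \(m\) and degree \(e\) has a line subbundle, defined over \(F\),
of degree at least \(e/m-g\).

Let \(\cN\subset\cV\) be an isotropic line subbundle of maximal degree
\(-h\), and suppose that \(h>7g\). Since \(\deg\cV=0\), the bundle
\(\cV/\cN\) has a line subbundle \(\cN_1\) of positive degree. Its
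inverse image \(P\subset\cV\) has rank two and degree
\(-h+\deg\cN_1\).

If \(q|_P=0\), then \(P\) contains an isotropic line subbundle of
degree greater than \(-h/2-g>-h\). If \(q|_P\ne0\), then \(q|_P\) is
the product of the projection \(P\to\cN_1\) and a nonzero map
\(P\to\cN_1^{-1}\), because it vanishes on \(\cN\). The kernel of the
second map is an isotropic line subbundle of degree at least
\(\deg P+\deg\cN_1>-h\). Both cases contradict maximality.
\end{proof}

Let \(E\) and \(E_0\) be framed \(A\)-lines over \(F\). Put
\[
 \cV=E\oplus E_0,\qquad q=n\perp-n_0.
\]
For a line bundle \(\cL\), consider the affine scheme
\[
 I_\cL=\{v\in H^0(\cV\otimes\cL):q(v)=0\text{ in }H^0(\cL^2)\}.
\]
The polar form of \(q\) identifies \(\cV\) with its dual. A section
\(v\) is regular exactly when the differential of these equations at
\(v\) is surjective.

\begin{proposition}\label{prop:isotropic}
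For each \(c\geq2g\) there is an integer \(d_0\), depending only on
\(c\) and \(g\), with the following property. Suppose that \(E\) and
\(E_0\) are \(c\)-bounded and that \(\cL=\OO(dp)\) with \(d\geq d_0\).
Then \(I_\cL\) is geometrically integral. If \(\rho(E)=\rho(E_0)\),
then \(I_\cL\) is rational over \(F\).
\end{proposition}
\begin{proof}
For the first assertion, we work over \(\overline F\). For \(d\geq c\),
the expected dimension of \(I_\cL\) is
\[
 e(d)=8(d+1-g)-(2d+1-g)=6d+7(1-g).
\]
Let \(i(d)\) be the maximum of \(\dim I_\cL\) over all line bundles of
degree \(d\), and put \(c_1=24(c+1)\). At regular points, \(I_\cL\) is
smooth of dimension \(e(d)\). The points vanishing at \(z\in C\) come
from \(I_{\cL(-z)}\). By Lemma~\ref{lem:regular}, the points that are
not regular therefore form a set of dimension at most
\begin{equation}\label{eq:bad}
 \max\{1+i(d-1),\ 2d+c_1\}.
\end{equation}
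Since \(i(c)\leq8(c+1)\), induction gives
\[
 i(d)\leq\max\{e(d),\ 2d+c_1\}\qquad\text{for all }d\geq c.
\]
Once \(e(d-1)\geq2d+c_1\), the bound \eqref{eq:bad} is at most
\(e(d)-5\). Then \(I_\cL\) is a complete intersection that is smooth in
codimension one, so it is normal. It is connected because it is a cone.
Hence it is integral.

Now work over \(F\), and suppose that \(\rho(E)=\rho(E_0)\). We claim
that \(\cV\) has a totally isotropic subbundle \(\Lambda\) of rank four
with
\[
 \deg\Lambda\geq-28g.
\]
If \(F\) splits \(A\), take \(\Lambda=V\oplus V_0\), the sum of the
first summands in \eqref{eq:split}. Otherwise,
Lemmas~\ref{lem:invariant} and~\ref{lem:cassels} give an isotropic line
subbundle \(\cN\) of degree at least \(-7g\). The action map
\(\cN\otimes A\to\cV\) is injective, because \(A_{F(C)}\) is a division
algebra. Its image is totally isotropic, because
\(q(vx)=q(v)\Nrd(x)\). We take \(\Lambda\) to be the saturation of the
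image.

The polar form gives an exact sequence
\[
 0\longrightarrow\Lambda\longrightarrow\cV
 \longrightarrow\Lambda^\vee\longrightarrow0.
\]
Thus \(\Lambda^\vee((c+1)p)\) is globally generated. From
\(\Lambda\simeq\bigwedge^3\Lambda^\vee\otimes\det\Lambda\), we see that
\(\Lambda\) is \(c'\)-bounded for \(c'=3c+3+30g\). Take \(d\) so large
that
\[
 4(d-c')>2d+12(c'+1).
\]
A general section of \(\Lambda^\vee\otimes\cL\) vanishes nowhere. By
\eqref{eq:sections} and Lemma~\ref{lem:regular}, it is regular.

Choose a linear splitting \(s\mapsto\widetilde s\) of the surjection
\(H^0(\cV\otimes\cL)\to H^0(\Lambda^\vee\otimes\cL)\). For
\(t\in H^0(\Lambda\otimes\cL)\), we have
\[
 q(\widetilde s+t)=q(\widetilde s)+s\cdot t.
\]
This is affine linear in \(t\). Over the open set of regular sections
\(s\), the scheme \(I_\cL\) is therefore a torsor under a vector
bundle. Since \(I_\cL\) is integral, it is rational over \(F\).
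\end{proof}

\subsection{A rational parametrization through Hecke modifications}

\begin{proposition}\label{prop:parametrization}
Let \(\xi\in\cR(C,F)\), and let \(E\) be the generic framed \(A\)-line,
defined over \(F(X)\). There is a geometrically integral variety \(T\)
over \(F(X)\) with the following properties.
\begin{enumerate}
\item The field \(F(X)(T)\) is purely transcendental over \(F\).
\item Over \(F(X)(T)\), we have \(\rho(E)=\xi\).
\item If \(\rho(E)=\xi\) over a field \(\Omega\supset F(X)\), then
\(T_\Omega\) is rational over \(\Omega\).
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:invariant}, there is a framed \(A\)-line \(E_0\) over
\(F\) with \(\rho(E_0)=\xi\). Choose \(c\geq2g\) such that \(E_0\) is
\(c\)-bounded. Put \(\cL=\OO(dp)\), where \(d\geq d_0\) and
\begin{equation}\label{eq:large}
 4(d-c)>2d+24(c+1).
\end{equation}
Let \(U\subset H^0(E_0\otimes\cL)\) be the open set of sections
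\(\psi\) for which \(n_0(\psi)\) has a reduced zero divisor not
containing \(p\). It is nonempty. Indeed, the sections of
\(E_0\otimes\cL\) generate first-order jets, so a double zero of
\(n_0(\psi)\) at a given point is a condition of codimension two.

Consider the triples \((E_1,\varphi,\psi)\), where \((E_1,n_1)\) is a
framed \(A\)-line and
\[
 \varphi\in H^0(E_1\otimes\cL),\qquad \psi\in U,\qquad
 n_1(\varphi)=n_0(\psi).
\]
We first describe these triples by projecting to \(U\). Fix \(\psi\),
and let \(Z\) be the zero divisor of \(n_0(\psi)\). The section
\(\varphi\) defines a map of modules
\[
 A\otimes\cL^{-1}\longrightarrow E_1,
\]
which is an isomorphism away from \(Z\). Near a geometric point of
\(Z\) with local parameter \(z\), it is multiplication by the matrix
\(\operatorname{diag}(z,1)\) in suitable bases. Its kernel on the fiber
is thus a two-dimensional right ideal of \(A\). These kernels give a
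morphism \(Z\to S\), where \(S\) is the Severi--Brauer conic of \(A\).

Conversely, a morphism \(Z\to S\) determines the Hecke modification
\[
 A\otimes\cL^{-1}\subset E_1\subset A\otimes\cL^{-1}(Z)
\]
consisting of the sections whose polar parts lie in the given ideals.
The same local description shows that \(n_1=n_0(\psi)\Nrd\) has no poles
and is nondegenerate on \(E_1\). The two constructions are mutually
inverse and work in families, as \(Z\) is finite \'etale over \(U\).
Hence the unframed pairs \((E_1,\varphi)\) are parametrized by the Weil
restriction of \(S_Z\).

A framing is determined by the image of \(\varphi(p)\) in
\(A\otimes\cL_p\). This image may be any element with the same reduced
norm as \(\psi(p)\). The framings are therefore parametrized by
\(\SL_1(A)\), an affine quadric with a smooth rational point. Thus the
triples form a smooth variety \(Q^+\) over \(U\), with geometrically
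connected fibers.

The pair \((E_0,\psi)\) itself gives a morphism \(Z\to S\). Over the
generic point of \(U\), we therefore have \(S_Z\simeq\PP^1_Z\), and the
Weil restriction is rational. It follows that \(Q^+\) is rational over
\(F\).

We next study the second projection. Let \(Q\subset Q^+\) be the open
set where \(E_1\) is stable. We claim that \(Q\) is nonempty and
dominates \(X_F\). This may be checked over \(\overline F\). The
sections \((\psi,\psi)\) of \((E_0\oplus E_0)\otimes\cL\) form a linear
space of dimension at least \(4(d-c)\), and a general one vanishes
nowhere. By \eqref{eq:large} and Lemma~\ref{lem:regular}, there is
\(\psi\in U\) for which \((\psi,\psi)\) is regular.

Every \(\SL_2\)-bundle on \(C\) deforms to a stable one. We may thus
deform the first copy of \(E_0\), with its framing, to a stable
\(A\)-line. Near the initial point, the spaces of sections form a
vector bundle over the base of the deformation. Regularity says that
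the scheme \(n_1(\varphi)=n_0(\psi)\) is smooth over this base at the
chosen solution. Hence there is a regular solution with \(E_1\) stable
and \(\psi\in U\). At this point \(Q\to X_F\) is smooth, which proves
the claim.

Let \(T\) be the generic fiber of \(Q\to X_F\). Then \(F(X)(T)=F(Q)\),
which gives (1). Moreover, \(T\) is a nonempty open subscheme of
\(I_\cL\) for the pair \((E,E_0)\). Its generic point is a nonzero
isotropic section, so Lemma~\ref{lem:invariant} gives (2).
Proposition~\ref{prop:isotropic} gives geometric integrality and (3);
here we use that \(d_0\) is independent of \(\Omega\).
\end{proof}

\subsection{A criterion for stable birationality}

The following result holds for every field \(K\supset\CC\) and every
quaternion algebra \(A\) over \(K\).

\begin{theorem}\label{thm:criterion}
The varieties \(X\) and \(X'\) are stably birational over \(K\) if and
only if there are bijections
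\[
 \beta_F:\cR(C,F)\longrightarrow\cR(C',F),\qquad F\supset K,
\]
compatible with extension of \(F\).
\end{theorem}
\begin{proof}
Let \(E\) and \(E'\) be the generic framed \(A\)-lines over \(K(X)\)
and \(K(X')\).

Suppose that the bijections exist, and put
\(\Omega_0=K(X\times X')\). Apply
Proposition~\ref{prop:parametrization} to the curve \(C\), the field
\(K(X')\), and the class \(\beta^{-1}\rho(E')\). Apply it also to the
curve \(C'\), the field \(K(X)\), and the class \(\beta\rho(E)\). We
obtain geometrically integral \(\Omega_0\)-varieties \(T\) and \(T'\)
such that the extensions
\[
 \Omega_0(T)/K(X'),\qquad \Omega_0(T')/K(X)
\]
are purely transcendental. Over any extension of \(\Omega_0\), the
equalities
\[
 \rho(E)=\beta^{-1}\rho(E'),\qquad \rho(E')=\beta\rho(E)
\]
are equivalent. By property (2), they hold over both \(\Omega_0(T)\)
and \(\Omega_0(T')\). By property (3), \(T'\) is rational over
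\(\Omega_0(T)\), and \(T\) is rational over \(\Omega_0(T')\). Thus
\(\Omega_0(T\times T')\) is purely transcendental over both \(K(X)\)
and \(K(X')\).

Conversely, fix a \(K\)-birational map
\(X\times\PP^r\dashrightarrow X'\times\PP^{r'}\). For \(F\supset K\),
write
\[
 \Omega_F=F(X\times\PP^r)=F(X'\times\PP^{r'}).
\]
Let \(\xi\in\cR(C,F)\), and choose \(T\) as in
Proposition~\ref{prop:parametrization}. The field \(\Omega_F(T)\) is
purely transcendental over \(F\). By Lemma~\ref{lem:homotopy}, there is
a unique \(\xi'\in\cR(C',F)\) that equals \(\rho(E')\) over
\(\Omega_F(T)\). We claim that, over every field
\(\Omega\supset\Omega_F\),
\begin{equation}\label{eq:implication}
 \rho(E)=\xi\quad\Longrightarrow\quad\rho(E')=\xi'.
\end{equation}
Indeed, the first equality makes \(\Omega(T)\) purely transcendental
over \(\Omega\). This field contains \(\Omega_F(T)\), so the second
equality holds over it. Lemma~\ref{lem:homotopy} shows that it already
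holds over \(\Omega\).

Taking \(\Omega=\Omega_F(T)\) shows that \eqref{eq:implication}
characterizes \(\xi'\). Hence \(\beta_F(\xi)=\xi'\) is independent of
the choices and is compatible with extension of \(F\). Exchanging the
curves gives maps \(\beta'_F\) in the opposite direction. Over
\(\Omega_F(T)\), we have \(\rho(E')=\xi'\). The analogue of
\eqref{eq:implication} then gives
\[
 \beta'_F(\xi')=\rho(E)=\xi
\]
over this field. By Lemma~\ref{lem:homotopy}, \(\beta'_F\beta_F\) is
the identity. By symmetry, so is \(\beta_F\beta'_F\).
\end{proof}

\subsection{Recovering the isogeny and proving the main theorem}

\begin{proposition}\label{prop:necessity}
Let \(K=\CC(a,b)\) and \(A=(a,b)\). If there are bijections \(\beta_F\)
as in Theorem~\ref{thm:criterion}, then there is an isogeny
\(J\to J'\) of odd degree.
\end{proposition}
\begin{proof}
Divide every \(\beta_F\) by the class \(\beta_K(1)\). We may then
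assume that \(\beta_F(\xi)\) is trivial if and only if \(\xi\) is
trivial. We will use the fact that, for complex abelian varieties \(B\)
and \(B'\), every rational map \(\PP^1\times B\dashrightarrow B'\) is
the sum of a homomorphism \(B\to B'\) and a constant.

Let \(s=\sqrt a\) be a coordinate on \(\PP^1\), and put
\[
 \widetilde\kappa=\CC(\PP^1\times J),\qquad \sigma(s,x)=(-s,-x).
\]
Let \(\kappa\) be the fixed field of \(\sigma\). Then
\(\widetilde\kappa=\kappa(\sqrt a)\), and \(F=\kappa((b))\) contains
\(K\). The projection \(x\) is a point of \(J(\widetilde\kappa)\) with
\(\sigma x=-x\). Represent it by a divisor \(\delta\) on
\(C_{\widetilde\kappa}\). By Hilbert's Theorem~90,
\[
 \delta+\sigma\delta=\dv f
 \qquad\text{for some }f\in\kappa(C)^\times.
\]
This function defines a class \(\xi\in\cR(C,F)\).

By Lemma~\ref{lem:reduction}(1), the class \(\beta_F(\xi)\) is
represented by a function \(f'\in\kappa(C')^\times\) with
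\(\dv f'=\delta'+\sigma\delta'\). The divisor \(\delta'\) has degree
zero, so
\[
 [\delta']=u(x)+y
\]
for a homomorphism \(u:J\to J'\) and a point \(y\in J'(\CC)\). Since
\(\delta'+\sigma\delta'\) is principal, \(2y=0\).

Now enlarge the field by putting
\[
 \widetilde\kappa_1=\CC(\PP^1\times J\times J'),\qquad
 \sigma(s,x,w)=(-s,\,-x,\,w-u(x)-y).
\]
This is an involution because \(2y=0\). Let \(\kappa_1\supset\kappa\)
be its fixed field, and put \(F_1=\kappa_1((b))\). In
\(J'(\widetilde\kappa_1)\), we have
\[
 [\delta']=w-\sigma w.
\]
By Lemma~\ref{lem:reduction}(2), the class \(\beta_F(\xi)\) becomes
trivial over \(F_1\). Hence \(\xi\) becomes trivial over \(F_1\). The
same lemma gives
\[
 x=\varepsilon-\sigma\varepsilon
 \qquad\text{for some }\varepsilon\in\Pic(C_{\widetilde\kappa_1}).
\]
After subtracting a multiple of \(p\), we may assume that
\(\varepsilon\) has degree zero. Then
\[
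 \varepsilon=\lambda(x)+\mu(w)+y_0,
\]
where \(\lambda:J\to J\) and \(\mu:J'\to J\) are homomorphisms and
\(y_0\in J(\CC)\). Substitution gives
\(x=2\lambda(x)+\mu(u(x)+y)\). Therefore
\[
 \operatorname{id}_J=2\lambda+\mu u.
\]
In particular, \(u\) is injective on \(J[2]\). Its kernel is
consequently finite of odd order, and \(\dim J\leq\dim J'\). By
symmetry, the dimensions are equal. Thus \(u\) is an isogeny of odd
degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(K=\CC(a,b)\) and \(A=(a,b)\). By Lemma~\ref{lem:translation} and
Theorem~\ref{thm:criterion}, condition (b) is equivalent to the
existence of compatible bijections \(\cR(C,F)\to\cR(C',F)\).
Proposition~\ref{prop:isogeny} constructs these bijections from (a),
and Proposition~\ref{prop:necessity} deduces (a) from them.
\end{proof}

\begin{remark}
In genus two, \(M(C)\) is rational for every \(C\). The Brauer classes
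therefore cannot be omitted from condition (b). In this genus,
Theorem~\ref{thm:main} classifies the classes
\(\gamma_C\in\Br(\CC(\PP^3))\) up to stable Cremona equivalence.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:coarse}]
By the theorem of King and Schofield \cite{KS} recalled in the
introduction, the two spaces in (1) are stably birational to \(M(C)\)
and \(M(C')\), respectively. Theorem~\ref{thm:main} gives (1).

For (2), let \(\ZZ_{(2)}\) be the ring of rational numbers with odd
denominator. The group \(\Sp_6(\ZZ_{(2)})\) is dense in
\(\Sp_6(\mathbf R)\), since it is dense in each root subgroup. Hence
the orbit of a period matrix of \(J\) under this group is dense in the
Siegel upper half-space. An odd multiple of any element of the group is
an integral matrix with odd determinant. Every point of the orbit
therefore represents a principally polarized abelian threefold related
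to \(J\) by an isogeny of odd degree. The Torelli map identifies the
coarse space \(\cM_3\) with an open subset of the moduli space of such
threefolds. The assertion now follows from (1).
\end{proof}

\begin{remark}
The necessity of an odd isogeny is proved for the pairs
\((M(C),\gamma_C)\). For the coarse spaces, we prove only sufficiency.
In particular, our arguments do not decide whether a Coble quartic is
stably rational. They show that, if one of them is, then the stably
rational ones are dense in moduli.
\end{remark}

\end{document}
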